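# From basic LP gaps to linear-degree sum-of-squares gaps: Vertex Cover and all deletion CSPs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Vertex Cover has integrality gap $2-\varepsilon$ for sum-of-squares (SoS) of degree $\Omega(N)$ on $N$-vertex graphs. We also prove that a $(2-\varepsilon)$-approximation in time $2^{N^{1-\Omega(1)}}$ would solve 3SAT in time $2^{n^{1-\Omega(1)}}$. Both results hold for every CSP in which variables may be deleted, including all monotone covering and packing CSPs, with the factor 2 replaced by the gap of the basic LP. For Max-CSPs, we show that every basic LP gap survives $N^{\Omega(1)}$ levels of Sherali–Adams, improving the $\Omega(\log N/\log\log N)$ bound of Ghosh and Tulsiani.

## 1. Introduction

Ghosh and Tulsiani [GT] showed that a gap for the basic LP of a Max-CSP persists for $\Omega(\log N/\log\log N)$ levels of the Sherali–Adams hierarchy. The underlying question goes back to the work of Arora, Bollobás and Lovász on Vertex Cover [ABL]: how much work does it take to beat the basic LP?

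### Definitions

An instance of a **deletion CSP** has a finite domain $D$ with a special symbol $*$. Each variable $v$ has a cost function $w_v:D\to[0,1]$. Each constraint consists of a tuple $e$ of distinct variables and a nonempty relation $P_e\subseteq D^e$ that is closed under replacing entries by $*$. We write $\mathrm{OPT}$ for the least average cost $\mathbb E_v\,w_v(x_v)$ of an assignment satisfying all constraints.

For Vertex Cover, $D=\{0,1\}$ and $*=1$. The class also contains the strict monotone CSPs of [KMTV] and the vertex-deletion version of every CSP.

The **basic LP** chooses distributions $\mu_v$ on $D$ and $\mu_e$ on $P_e$, such that $\mu_e$ has marginal $\mu_v$ at each $v\in e$. We write $\mathrm{LP}$ for the least expected average cost.

A function has degree at most $t$ if it is a sum of functions of at most $t$ variables each. A degree-$t$ *pseudoexpectation* is a linear functional $\tilde{\mathbb E}$ on such functions with:

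- $\tilde{\mathbb E}1=1$;
- $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le t/2$;
- $\tilde{\mathbb E}[p\cdot\mathbf 1(x_e\notin P_e)]=0$ whenever $\deg p\le t-|e|$.

We write $\mathrm{SoS}_t$ for the least pseudoexpected cost. An instance has *the type of* $I_0$ if it uses only relations and cost functions occurring in $I_0$.

### Results

**Theorem 1.** For every deletion CSP instance $I_0$ and every $\varepsilon>0$, there is $\delta>0$ such that the following holds. For infinitely many $N$ there is an $N$-variable instance $I$ of the type of $I_0$, with each variable in at most $1/\delta$ constraints, such that
$$\mathrm{OPT}(I)\ge \mathrm{OPT}(I_0)-\varepsilon,\qquad \mathrm{SoS}_{\delta N}(I)\le \mathrm{LP}(I_0)+\varepsilon .$$

**Theorem 2.** For every $I_0$ and all $\varepsilon,\beta>0$, there are $\gamma>0$ and a deterministic reduction running in time $2^{O(n^{1-\gamma})}$ that maps a 3CNF $\varphi$ with $n$ clauses to an instance $I$ of the type of $I_0$, with $O(n^{1+\beta})$ variables, such that:

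- if $\varphi$ is satisfiable, then $\mathrm{OPT}(I)\le\mathrm{LP}(I_0)+\varepsilon$;
- otherwise, $\mathrm{OPT}(I)\ge\mathrm{OPT}(I_0)-\varepsilon$.

Hence distinguishing the two cases in time $2^{O(N^{1-\beta})}$ would decide 3SAT in time $2^{O(n^{1-\min(\gamma,\beta^2)})}$.

Take $I_0$ to be a large complete graph or hypergraph. The two theorems then give the following gaps in the fraction of vertices used:

- $\frac12+\varepsilon$ versus $1-\varepsilon$ for unweighted Vertex Cover;
- $\frac1k+\varepsilon$ versus $1-\varepsilon$ for vertex cover in $k$-uniform hypergraphs;
- $\varepsilon$ versus $1-\varepsilon$ for Odd Cycle Transversal.

Theorem 2 is an unconditional reduction. It does not need the Exponential Time Hypothesis, which recent preprints claim to refute. It gives a lower bound of $2^{N^{1-o(1)}}$ under the weaker hypothesis that 3SAT needs time $2^{n^{1-o(1)}}$ (compare "Almost ETH" in [AE]).

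The last result is in the setting of [GT]. There, a $(c,s)$ gap instance has relaxation value at least $c$, while every assignment satisfies less than an $s$ fraction of the constraints.

**Theorem 3.** Suppose Max-CSP$(P)$, for a predicate $P:[q]^k\to\{0,1\}$, has a $(c,s)$ gap instance for the basic LP. For every $\varepsilon>0$ there is $\delta>0$ such that, for infinitely many $N$, it has an $N$-variable $(c-\varepsilon,s+\varepsilon)$ gap instance for $N^\delta$ levels of Sherali–Adams.

For Boolean predicates, [KMR] extends this to all LP extended formulations of size $2^{N^{\delta'}}$. By [HST], the exponent in Theorem 3 must in general tend to zero with $\varepsilon$. Theorem 1 shows that no such loss occurs when one deletes variables instead of constraints.

### Previous results

For Vertex Cover, the gap $2-\varepsilon$ was known for $\Omega(N)$ rounds of the Lovász–Schrijver LP hierarchy [STT] and for $N^{\delta(\varepsilon)}$ levels of Sherali–Adams [CMM]. To my knowledge it was open at linear level even for Sherali–Adams. For SoS, the gap $7/6-\varepsilon$ was known at linear degree [Sch], and $1.36$ at degree $N^{\delta}$ [Tul].

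Khot and Regev [KR] proved factor $2-\varepsilon$ hardness under the Unique Games Conjecture, and [KMTV] extended this to strict monotone CSPs. A proof of that conjecture was announced in 2026 [OAI]. However, Unique Games has subexponential algorithms, including SoS algorithms [ABS, BRS]. That route therefore yields only degree $N^{\delta(\varepsilon)}$ and time $2^{N^{\delta(\varepsilon)}}$, with $\delta(\varepsilon)\to0$. It leaves open whether Vertex Cover has a similar subexponential algorithm.

For near-exponential time, the best factors I know of are $7/6-\varepsilon$ for graphs [Hås, MR] and $k-1-\varepsilon$ for $k$-uniform hypergraphs [ML]. The latter has the finer time bound $2^{N/\mathrm{polylog}N}$ under ETH.

### Method and credit

We reduce from games with many provers whose questions are nearly independent. Sections 2 and 3 show that, if such a game is sound against coalitions, certain Lipschitz functions are concentrated. Section 4 uses this to transfer any basic LP gap. Only near-independence is needed, so the game can live on a bounded-degree high-dimensional expander, which has linear size. Sections 5–7 construct the games.

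Using an LP gap instance as a template follows [KMTV, GT]. Placing a PCP on a high-dimensional expander by routing follows [BMV], with a different routing argument. Lemma 10 adapts the miss/match idea of [FK].

I recall that OpenAI's 2026 release also contains a direct NP-hardness proof for Vertex Cover from Label Cover. I have not been able to consult it. The general plan of summing random tables and decoding the gradient of a distance function may be due to that work, and I claim no priority for that plan or for NP-hardness. Nothing below relies on that work or on [OAI].

## 2. Good games

The *maximal correlation* $\mathrm{mc}(X,Y)$ is the supremum of $\mathrm{Cov}(\phi(X),\psi(Y))$ over functions of variance at most 1.

An **$r$-prover game** consists of a finite probability space $\Omega$, question maps $\omega\mapsto\omega_j$ for $j\in[r]$, an alphabet $\Sigma$, and accepted sets $A_\omega\subseteq\Sigma^r$. A strategy gives answers $a(\omega)=(a_j(\omega_j))_j$. It is *perfect* if it is always accepted.

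Write $\omega_S=(\omega_j)_{j\in S}$ and $\omega_{-i}=\omega_{[r]\setminus\{i\}}$. Points $\omega,\omega'$ are *neighbours* if $\omega_{-i}=\omega'_{-i}$ for some $i$.

The game is **$\lambda$-good** if the following two conditions hold.

**(G1)** For all $S$ and distinct $i,k\notin S$, conditioned on any value of $\omega_S$, we have $\mathrm{mc}(\omega_i,\omega_k)\le\lambda$.

**(G2)** For all disjoint $B\ni j$ and $B'\ni k$, and all functions $\alpha,\alpha'$ into $\Sigma$,
$$\Pr_\omega\big[\exists a\in A_\omega:\ a_j=\alpha(\omega_B),\ a_k=\alpha'(\omega_{B'})\big]\le\lambda .$$

Suppose we are given lists $L_{j,i}(\omega_{-i})\subseteq\Sigma$ for all $i\neq j$. Define the *dependence set* of an answer $b$ of prover $j$ by
$$B_j(\omega,b)=\{j\}\cup\{i\ne j: b\notin L_{j,i}(\omega_{-i})\}.$$

**Lemma 4.** For all $r\ge2$, $K\ge1$ and $\theta\in(0,1)$ there is $\lambda>0$ such that the following holds in every $\lambda$-good game, for all lists of size at most $K$. With probability at least $1-\theta$, for every $a\in A_\omega$, the sets $B_j(\omega,a_j)$, $j\in[r]$, pairwise intersect.

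*Proof.* Put $\xi=\theta/(4r^32^r)$ and $K_{r-1}=K$. For $m=r-2,\dots,1$, put $\tau_m=\xi/K_{m+1}$ and $K_m=rK_{m+1}/\tau_m$.

For each proper subset $S\ni j$ of $[r]$, we define a list $L_j^S(\omega_S)$ by downward induction. Start with $L_j^{[r]\setminus\{i\}}=L_{j,i}$. For $|S|=m\le r-2$, let
$$L_j^S=\{b:\ \Pr[b\in L_j^{S\cup\{i\}}\mid\omega_S]\ge\tau_m\text{ for some }i\notin S\}.$$
Inductively, $|L_j^S|\le K_m$.

Fix distinct $i,k\notin S$ and condition on $\omega_S$. Let $p_b$ and $p'_b$ be the probabilities that $b$ lies in $L_j^{S\cup\{i\}}$ and in $L_j^{S\cup\{k\}}$. By (G1), the probability that some $b\notin L_j^S$ lies in both is at most
$$\sum_{b\notin L_j^S}\big(p_bp'_b+\lambda\sqrt{p_bp'_b}\big)\le(\tau_m+\lambda)K_{m+1}\le2\xi,$$
provided $\lambda K_1\le\xi$.

So, outside an event of probability $\theta/2$, we have $L_j^{S\cup\{i\}}\cap L_j^{S\cup\{k\}}\subseteq L_j^S$ for all $j,S,i,k$. Downward induction then gives
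$$\bigcap_{i\notin B}L_{j,i}\subseteq L_j^B\qquad\text{for every proper subset }B\ni j.$$

Suppose now that $a\in A_\omega$ has disjoint dependence sets $B\ni j$ and $B'\ni k$. Then $a_j\in L_j^B(\omega_B)$ and $a_k\in L_k^{B'}(\omega_{B'})$. Apply (G2) to each choice of $j,k,B,B'$ and of a position in each list. The total probability is at most $r^24^rK_1^2\lambda$, which is at most $\theta/2$ for small $\lambda$. ∎

## 3. Concentration

Fix an integer $R$. A *table* is an array $h\in\mathbb R^{[r]\times\Sigma\times[R]}$. For $a\in\Sigma^r$, define $h(a)\in\mathbb R^R$ and a seminorm by
$$h(a)_c=\sum_{j=1}^r h(j,a_j,c),\qquad \|h\|_\omega=\max_{a\in A_\omega}\|h(a)\|_\infty .$$
The maximum of the empty set is $0$.

Let $\phi(x)=\frac{15}{16}(1-x^2)^2$ on $[-1,1]$. This probability density has variance $1/7$. We use two of its properties.

- Since $(-\log\phi)''\ge4$, products of $\phi$ satisfy the Poincaré inequality $\mathrm{Var} f\le\mathbb E\|\nabla f\|_2^2$ [BL].
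- The function $\psi=-\phi'/\phi=4x/(1-x^2)$ has mean $0$ and second moment $10$ under $\phi$.

For $\theta\in(0,1)$, a *random table* is $h=u+\sqrt\theta z$, where all entries of $u$ and $z$ are independent with density $\phi$. It lies in the box $\mathcal B$ of tables with entries in $[-1-\sqrt\theta,1+\sqrt\theta]$.

**Proposition 5.** For every $\theta\in(0,1)$ and every sufficiently large $r$, there is $\lambda>0$ such that the following holds in every $\lambda$-good $r$-prover game. Suppose real functions $F_\omega$ on tables satisfy

1. $|F_\omega(h)-F_\omega(h')|\le\|h-h'\|_\omega$ for all $h,h'$;
2. $|F_\omega(h)-F_{\omega'}(h)|\le6$ for all neighbours $\omega,\omega'$ and all $h\in\mathcal B$.

Then $\mathbb E_\omega\mathrm{Var}_h F_\omega(h)\le3\theta r$.

*Proof.* Let $p$ be a gradient of any function satisfying condition 1. Then $\langle p,h\rangle\le\|h\|_\omega$ for every $h$. Take $h$ to be the sign pattern of $p$ on the $j$th block and zero elsewhere, and then take $h=p$. This gives
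$$\sum_{b,c}|p(j,b,c)|\le1,\qquad \|p\|_2^2\le\|p\|_\omega\le r. \tag{1}$$

Let $G_\omega(u)=\mathbb E_zF_\omega(u+\sqrt\theta z)$. It is continuously differentiable and also satisfies condition 1. The law of total variance, the Poincaré inequality and (1) give
$$\mathrm{Var}_hF_\omega\le\theta r+\mathbb E_u\|\nabla G_\omega(u)\|_2^2 .$$
Fix $u$ and write $p^\omega=\nabla G_\omega(u)$. By (1), it suffices to prove
$$\Pr_\omega\big[\|p^\omega\|_2^2>\theta r\big]\le\theta. \tag{2}$$

For each coordinate $\iota$, integration by parts gives
$$p^\omega_\iota=\theta^{-1/2}\,\mathbb E_z\big[F_\omega(u+\sqrt\theta z)\,\psi(z_\iota)\big].$$
The functions $\psi(z_\iota)$ are orthogonal with squared norm $10$. So Bessel's inequality and condition 2 show that neighbours satisfy
$$\|p^\omega-p^{\omega'}\|_2^2\le360/\theta. \tag{3}$$

For each $i$ and each value of $\omega_{-i}$, fix a point $\omega^{(i)}$ having that value. Define
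$$L_{j,i}(\omega_{-i})=\{b:\ \max_c|p^{\omega^{(i)}}(j,b,c)|\ge\theta/4\}.$$
By (1), these lists have size at most $4/\theta$.

Suppose $\|p^\omega\|_2^2>\theta r$. By (1), there are $a\in A_\omega$ and $c\in[R]$ with $\sum_j|p^\omega(j,a_j,c)|>\theta r$. Each term is at most $1$, so the set
$$J=\{j:|p^\omega(j,a_j,c)|\ge\theta/2\}$$
has more than $\theta r/2$ elements.

If $j\in J$ and $i\in B_j(\omega,a_j)\setminus\{j\}$, then $p^\omega$ and $p^{\omega^{(i)}}$ differ by more than $\theta/4$ in coordinate $(j,a_j,c)$. By (3), each $i$ therefore lies in at most $\Lambda=1+5760/\theta^3$ of the sets $B_j(\omega,a_j)$ with $j\in J$.

Thus at most $r\Lambda^2$ ordered pairs in $J^2$ have intersecting dependence sets. If $r\ge4\Lambda^2/\theta^2$, this is less than $|J|^2$, so two of the sets are disjoint. Lemma 4 now gives (2). ∎

## 4. Transferring a basic LP gap

Call a game *$\varepsilon$-balanced* if every point has probability at most $(1+\varepsilon)/|\Omega|$. Any game can be balanced by splitting each $\omega$ into $\lceil|\Omega|\Pr(\omega)/\varepsilon\rceil$ equally likely copies. This multiplies $|\Omega|$ by at most $1+1/\varepsilon$ and preserves goodness and perfect strategies.

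**Proposition 6.** For every $I_0$ and $\varepsilon\in(0,1/4)$ there are $r\ge3$, $T$ and $\lambda>0$ with the following property. From an $\varepsilon$-balanced $r$-prover game with a constant-size alphabet, one can build in polynomial time an instance $I$ of the type of $I_0$. Its variables form blocks of equal, constant size, indexed by $\Omega$, and:

**(a)** Every strategy $a$ defines an assignment $x^a$. Its values in block $\omega$ depend only on $a(\omega)$ and have average cost at most $\mathrm{LP}(I_0)+\varepsilon$.

**(b)** Every constraint has a base point $\omega$, and its variables lie in blocks within $T$ neighbour steps of $\omega$. It is satisfied by $x^a$ if $a$ is accepted at all points within $T$ steps of $\omega$.

**(c)** If the game is $\lambda$-good, then $\mathrm{OPT}(I)\ge\mathrm{OPT}(I_0)-3\varepsilon$.

*Proof.* Let $I_0$ have $m$ variables and arity at most $k_0$.

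**Encoding the LP solution.** Take a rational optimal LP solution with common denominator $R$. Choose maps $f_v:[R]\to D$ and $f_e:[R]\to P_e$ that send the uniform distribution to $\mu_v$ and $\mu_e$. The marginals agree, so for each $v\in e$ there is a permutation $\pi_{e,v}$ of $[R]$ with
$$f_v(\pi_{e,v}(c))=f_e(c)_v\qquad\text{for all }c. \tag{4}$$

Choose $\eta>0$ small in terms of $R$ and $\varepsilon$, then $\theta$ small, then $r$ large. Put $T=\lceil\eta\sqrt r\rceil$ and take $\lambda$ from Proposition 5.

**A finite metric space.** Split the range of one entry of a random table into equally likely intervals of length less than $1/r$. Round each interval to a rational point inside it. Let $\mathcal T$ be the finite set of rounded tables. The rounding $[h]$ of a random table is uniform on $\mathcal T$, and $\|h-[h]\|_\omega\le1$.

On $Y=\Omega\times\mathcal T$, put two kinds of edges:

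- join $(\omega,h)$ to $(\omega,h')$ with length $\|h-h'\|_\omega$;
- join $(\omega,h)$ to $(\omega',h)$ with length $4$ when $\omega,\omega'$ are neighbours.

Let $d$ be the shortest-path distance. A permutation $\pi$ of $[R]$ acts on $Y$ by $\pi(\omega,h)=(\omega,\pi h)$, where $(\pi h)(j,b,\pi(c))=h(j,b,c)$.

**The instance.** The variables of $I$ are the pairs $(v,y)$ with $y\in Y$, and $(v,y)$ has cost function $w_v$. For each constraint $e$ of $I_0$, each $y=(\omega,h)$, and each choice of points $(y_v)_{v\in e}$ with
$$d(y_v,\pi_{e,v}y)\le T\qquad(v\in e),$$
impose $P_e$ on $((v,y_v))_{v\in e}$. The base point of this constraint is $\omega$.

**Proof of (a).** Put $Z(\omega,h)=h(a(\omega))\in\mathbb R^R$. Say that $c$ *wins* at $y$ if $Z(y)_c>Z(y)_{c'}+2T$ for all $c'\neq c$. Set $x^a_{(v,y)}=f_v(c)$ if $c$ wins at $y$, and $x^a_{(v,y)}=*$ if there is no winner.

Fix $\omega$ and let $h\in\mathcal T$ be uniform. By symmetry, each $c$ wins with probability at most $1/R$. For $c\ne c'$, the difference $Z_c-Z_{c'}$ is within $2$ of a sum of $r$ i.i.d. variables, each bounded by $4$ and of variance at least $2/7$. By the Berry–Esseen theorem, the probability that there is no winner is $O(R^2(T+1)/\sqrt r)=O(R^2\eta)$, with an absolute constant. This is at most $\varepsilon$ by the choice of $\eta$, proving (a).

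**Proof of (b).** Along an edge of the second kind, $Z$ changes by at most $4$ in $\ell_\infty$. Along an edge of the first kind at a point where $a$ is accepted, it changes by at most the edge length. Under the hypothesis of (b), therefore,
$$\|Z(y_v)-Z(\pi_{e,v}y)\|_\infty\le T.$$
Let $c_0$ maximize $Z(y)_c$. A winner at $y_v$ must be the unique maximizer of $Z(\pi_{e,v}y)$, and so equals $\pi_{e,v}(c_0)$. By (4), the constraint receives the tuple $f_e(c_0)\in P_e$ with some entries replaced by $*$. Hence it is satisfied.

**Proof of (c).** Let $x$ be feasible for $I$, and let $Y_{v,b}=\{y:x_{(v,y)}=b\}$ for $b\in D$. The function $F(y)=\min(T,d(y,Y_{v,b}))$ is 1-Lipschitz. Extend it to all tables by
$$F_\omega(h)=\min_{g\in\mathcal T}\big(F(\omega,g)+\|h-g\|_\omega\big).$$
This satisfies condition 1 of Proposition 5 and agrees with $F$ on $\mathcal T$. So $|F_\omega(h)-F(\omega,[h])|\le1$ on $\mathcal B$, which gives condition 2. It follows that
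$$\mathbb E_\omega\mathrm{Var}_{h\in\mathcal T}F(\omega,h)\le6\theta r+2.$$

Within $\{\omega\}\times\mathcal T$, let $\alpha_{v,b}$ be the fraction of points in $Y_{v,b}$, and let $\alpha'_{v,b}$ be the fraction at distance more than $T$ from $Y_{v,b}$. The variance above is at least $T^2\alpha_{v,b}\alpha'_{v,b}$. By the choice of $\theta$ and $r$,
$$\mathbb E_\omega\sum_{v,b}\alpha_{v,b}\alpha'_{v,b}\le\frac{m|D|(6\theta r+2)}{T^2}\le\frac{\varepsilon^2}{k_0|D|}.$$
By Markov's inequality and balance, the sum is less than $\varepsilon/(k_0|D|)$ in at least a $1-2\varepsilon$ fraction of the blocks. Fix such a block.

For each $v$, let $b_v$ be a cheapest value among those with $\alpha_{v,b}\ge\varepsilon/|D|$. Then $\alpha'_{v,b_v}<1/k_0$. For each constraint $e$ of $I_0$, a union bound gives $y\in\{\omega\}\times\mathcal T$ with $d(\pi_{e,v}y,Y_{v,b_v})\le T$ for all $v\in e$. Feasibility of $x$ implies $(b_v)_{v\in e}\in P_e$.

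So $(b_v)_v$ is feasible for $I_0$. For each $v$, the values excluded when choosing $b_v$ have total frequency at most $\varepsilon$. The block therefore has average cost at least $\mathrm{OPT}(I_0)-\varepsilon$. Averaging over blocks proves (c). ∎

## 5. Games on high-dimensional expanders

**Lemma 7.** For every $r\ge3$ and $\lambda_1>0$ there is $\Delta$ such that, for every $N_0$, one can construct in time $\mathrm{poly}(N_0)$ a set $X\subseteq X_1\times\dots\times X_r$ with $N_0\le|X|\le\Delta N_0$ and these properties:

1. For nonempty $B\subseteq[r]$, the projection $x\mapsto x_B$ onto its image $X_B$ has fibres of equal size, at most $\Delta$.
2. For uniform $x\in X$ and pairwise disjoint $S,B,B'$, conditioned on any value of $x_S$, we have $\mathrm{mc}(x_B,x_{B'})\le\lambda_1$.

*Proof.* We use the complexes of Kaufman and Oppenheim [KO]; see also [HS]. Fix a large prime $p$. For large $n$, they give explicit subgroups $K_1,\dots,K_r$ of $G=\mathrm{SL}_r(\mathbb F_p[t]/t^n)$, with trivial intersection and with size bounded in terms of $p$ and $r$. The top faces are
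$$X=\{(gK_1,\dots,gK_r):g\in G\}.$$
Their theorem states that the weighted 1-skeleton of every link has second eigenvalue at most $\lambda_0=1/(\sqrt p-r+2)$.

Increasing $n$ by one multiplies $|G|$ by a constant, and $G$ acts transitively on $X$. This gives the size bound and property 1.

Consider a link with $m$ remaining types. Take mean-zero, unit-variance functions $f(x_i)$ and $g(x_k)$, and extend them by zero to the other types. The resulting function has Rayleigh quotient $\mathbb E[fg]/(m-1)$. So all conditional maximal correlations between single coordinates are at most $r\lambda_0$.

Let $M(B,B')$ be the largest conditional maximal correlation as in property 2. For $f=f(x_B,x_i)$ and $g=g(x_{B'})$, we have
$$\mathrm{Cov}(f,g)=\mathbb E\,\mathrm{Cov}(f,g\mid x_B)+\mathrm{Cov}(\mathbb E[f\mid x_B],g).$$
Hence $M(B\cup\{i\},B')\le M(\{i\},B')+M(B,B')$. Induction gives $M(B,B')\le r^3\lambda_0$, which is at most $\lambda_1$ for large $p$. ∎

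Call a biregular bipartite graph a *$\lambda_1$-expander* if the endpoints of a uniform edge have maximal correlation at most $\lambda_1$. For disjoint nonempty $B,B'$, let $H_{B,B'}$ have sides $X_B,X_{B'}$ and edge set $X_{B\cup B'}$. It is a $\lambda_1$-expander with $\Theta(N_0)$ vertices and degrees at most $\Delta$.

A *side space* $\mathcal Q$ is a finite probability space with two random variables $q,q'$. In a *two-prover game over $H$ with side space $\mathcal Q$*, the verifier picks a uniform edge $uu'$ and an independent point of $\mathcal Q$. It sends $(u,q)$ to the first prover and $(u',q')$ to the second. Its test may depend on all of its randomness.

**Lemma 8.** Let $\lambda_1\le\lambda$ and $\mathrm{mc}(q,q')\le\lambda$. Suppose that for each ordered pair $(B,B')$ we have a two-prover game over $H_{B,B'}$, with side space $\mathcal Q$ and constant-size answers. These games combine into an $r$-prover game on $\Omega=X\times\mathcal Q^{\binom r2}$ with a constant-size alphabet, such that:

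- if they all have perfect strategies, so does the combined game;
- if they all have value at most $\lambda$, the combined game is $\lambda$-good.

*Proof.* The factor $\mathcal Q$ indexed by $j<k$ supplies a pair $(q_{jk},q_{kj})$. Put $\omega_j=(x_j,(q_{jk})_{k\ne j})$.

For each $j<k$ and each disjoint $B\ni j$, $B'\ni k$, the answers contain the following entries for the game over $H_{B,B'}$:

- Prover $j$ answers $(u,q_{jk})$ for every $u\in X_B$ with $u_j=x_j$.
- Prover $k$ answers $(u',q_{kj})$ for every $u'\in X_{B'}$ with $u'_k=x_k$.

The verifier requires that the entries for $u=x_B$ and $u'=x_{B'}$ win that game. Each prover gives a bounded number of entries, and perfect strategies clearly combine.

For (G1), condition on $\omega_S$. Then $(\omega_i,\omega_k)$ is made of independent pairs: $(x_i,x_k)$, $(q_{ik},q_{ki})$, and pairs with one constant member. The maximal correlation of a product of independent pairs is the largest of their maximal correlations [Wit].

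For (G2), fix all side factors except the one for $\{j,k\}$. Then $\omega_B$ is a function of $(x_B,q_{jk})$, and $\omega_{B'}$ is a function of $(x_{B'},q_{kj})$. So $\alpha,\alpha'$ define a strategy for the corresponding two-prover game. It wins whenever the event in (G2) occurs. ∎

## 6. Proof of Theorem 1

Take $r,T,\lambda$ from Proposition 6, applied with $\varepsilon/3$. Put $\kappa=\lambda/4$ and take $X$ from Lemma 7 with $\lambda_1=\kappa/4$. Let $Q\ge\Delta$ be a power of $2$ with $Q^{\lambda/2}>2$. The side space is a single point.

**The games.** Fix one graph $H=H_{B,B'}$, with edge set $E$. For a vertex $u$ of degree $d_u$, let $C_u$ be a Reed–Solomon code over $\mathbb F_Q$ of dimension $\lfloor\kappa d_u\rfloor$, with coordinates indexed by the edges at $u$. Choose independent uniform shifts $\sigma_u\in\mathbb F_Q^{d_u}$.

On question $u$, a prover assigns field elements to the edges at $u$. The verifier checks that each answer lies in its coset $\sigma_u+C_u$, and that the two answers agree on the chosen edge.

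There are at most $Q^{2\kappa|E|}$ ways to choose one codeword at each vertex. For each choice, the shifted codewords agree on each edge independently with probability $1/Q$. So the probability that the value exceeds $\lambda$ is at most
$$Q^{2\kappa|E|}\,2^{|E|}\,Q^{-\lambda|E|}<1.$$

Fix shifts for which every game has value at most $\lambda$. Lemma 8 and Proposition 6 give an instance $I$ with $N=\Theta(N_0)$ variables and $\mathrm{OPT}(I)\ge\mathrm{OPT}(I_0)-\varepsilon$. Each point of $\Omega=X$ has at most $r\Delta$ neighbours, so each variable lies in boundedly many constraints.

**A pseudoexpectation.** We follow the method of Grigoriev [Gri] and Schoenebeck [Sch]. Work in the disjoint union of the graphs $H_{B,B'}$. Put a field element on each edge and write it in bits, using a basis over $\mathbb F_2$. For a set $S$ of bits, let $\chi_S$ be its $\pm1$ parity.

A *check* at $u$ is a set $S$ of bits on edges at $u$ such that $\chi_S$ is constant on $\sigma_u+C_u$. That constant is its *sign*. Any $\lfloor\kappa d_u\rfloor$ coordinates of a random codeword are jointly uniform. So a nonempty check touches more than $\kappa d_u$ edges.

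A *derivation* chooses one check at each vertex. Its *result* is their symmetric difference and its sign is the product of their signs. Its *volume* is the total degree of the vertices with nonempty checks. Derivations can be added vertex by vertex.

Let $V_0=\frac\kappa2\min_H|E(H)|=\Omega(N)$. We claim:
$$\text{a derivation of volume }V\le V_0\text{ has a result of size at least }\kappa V/2. \tag{5}$$
It suffices to treat one graph. Suppose the vertices with nonempty checks occupy fractions $\alpha,\alpha'$ of its sides. Then $V=(\alpha+\alpha')|E|$ and $\alpha+\alpha'\le\kappa/2$. By expansion, these vertices span at most
$$(\alpha\alpha'+\lambda_1\sqrt{\alpha\alpha'})|E|\le\kappa V/4$$
edges. So at least $\kappa V-2\cdot\kappa V/4$ edges are touched by exactly one check, proving (5).

Put $t_0=\kappa V_0/6$. Call a set of at most $t_0$ bits *derivable* if it is the result of a derivation of volume at most $V_0/3$. By (5), this derivation is unique, because the sum of two such derivations has empty result. Also by (5), if $S,S'$ are derivable and $|S\triangle S'|\le t_0$, then $S\triangle S'$ is derivable, with the product sign.

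Define $\tilde{\mathbb E}\chi_S$ to be the sign if $S$ is derivable, and $0$ otherwise. On sets of size at most $t_0/2$, the relation "$S\triangle S'$ is derivable" is an equivalence relation. Within the class of $S_0$,
$$\tilde{\mathbb E}[\chi_S\chi_{S'}]=\tilde{\mathbb E}[\chi_{S\triangle S_0}]\,\tilde{\mathbb E}[\chi_{S'\triangle S_0}],$$
and entries between different classes vanish. Thus $\tilde{\mathbb E}p^2\ge0$ whenever $\deg p\le t_0/2$.

In particular, on any set of at most $t_0/2$ bits, $\tilde{\mathbb E}$ is the expectation under a true distribution. For large $N$, every single check is derivable. So this distribution satisfies the coset condition at every vertex whose bits all belong to the set.

**Transfer to $I$.** An assignment $z$ of the bits defines a strategy, in which the provers report the values in $z$. This gives an assignment $x(z)$ to $I$. By Proposition 6:

- each block of $x(z)$ depends on $O(1)$ bits and always has average cost at most $\mathrm{LP}(I_0)+\varepsilon$;
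- each constraint of $I$ is implied by $O(1)$ coset conditions.

Consider the functional $p\mapsto\tilde{\mathbb E}[p(x(z))]$ in degree $\delta N$, for a small constant $\delta$. Substitution multiplies degree by $O(1)$, so the functional is nonnegative on squares.

If $p$ depends on at most $\delta N$ variables, use the true distribution on the bits underlying $p$, a given constraint, and the coset conditions implying that constraint. This gives $\tilde{\mathbb E}[p\cdot\mathbf 1(x_e\notin P_e)]=0$. Finally, the cost bound holds block by block. Hence $\mathrm{SoS}_{\delta N}(I)\le\mathrm{LP}(I_0)+\varepsilon$. ∎

## 7. Proof of Theorem 2

We must now encode 3SAT in games over the prescribed graphs $H_{B,B'}$. We use two published results.

**Almost-linear Label Cover** [MR; see also Mos]. For every constant $\sigma>0$, 3SAT of size $n$ reduces in polynomial time to Label Cover (a two-prover projection game) of size $n^{1+o(1)}$, with completeness $1$ and soundness $\sigma$. The graph is biregular, and the degrees and alphabet sizes are constant.

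**Assignment testers** [DR, BGHSV]. There are a constant $c_0\in(0,0.01]$ and a polynomial-time map from a circuit $\mathcal U$ to a 3CNF on its inputs and auxiliary variables, with two properties. Every accepted input extends to a satisfying assignment. Every assignment violating at most a $c_0$ fraction of the clauses has its input part within relative distance $1/300$ of an accepted input.

An *$M$-bit system* on a bipartite graph gives each edge $e=uu'$ a circuit $C_e(y_u,y_{u'})$. Each of the two inputs, and the description of the circuit, has $M$ bits.

### Routing on an arbitrary expander

**Lemma 9.** For all $\rho,\gamma\in(0,1/2)$, the following holds for sufficiently small $\lambda_1>0$. Let $\varphi$ be a 3CNF of large size $n$, and let $H$ be a bounded-degree $\lambda_1$-expander with $\Theta(n^{1-\gamma})$ vertices. In time $2^{O(n^{1-\gamma})}$ one can compute an $\lceil n^{4\gamma}\rceil$-bit system on $H$ such that:

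- if $\varphi$ is satisfiable, so is the system;
- otherwise, every assignment satisfies less than a $\rho$ fraction of the edges.

*Proof.* Put $\tau=\rho/3$, and reduce $\varphi$ to Label Cover with soundness $\sigma<\tau^4/144$. By taking disjoint copies, assume it has between $n$ and $n^{1+o(1)}$ left vertices. Assign these as evenly as possible to *hosts* in one side $U$ of $H$.

A *test* is a right vertex with an ordered pair of incident Label Cover edges. A labelling of the left vertices *passes* the test if the two projections agree. If $\varphi$ is unsatisfiable, at most a $\sigma$ fraction of tests pass, as one sees by labelling each right vertex from a random neighbour.

The two hosts $u_1,u_2$ of a random test are i.i.d. given its right vertex. Each is uniform on $U$ up to a factor $1+o(1)$.

Assume $\lambda_1\le\tau/2$, and let $\ell$ be least with $(\lambda_1/\tau)^\ell\le1/(2|V(H)|)$. After at least $\ell$ steps, all transition probabilities of the random walk on $H$ are between $1/2$ and $3/2$ times uniform on the appropriate side. For small enough $\lambda_1$, we also have $\tau^{2\ell}\ge n^{-\gamma/3}$.

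Fix $E'\subseteq E(H)$ of density at least $\rho$. Call a test *promising* for $E'$ if a uniform length-$2\ell$ walk between its hosts stays in $E'$ with probability at least $n^{-\gamma/2}$.

**Many tests are promising.** Starting from $E'$, repeatedly delete any vertex whose remaining degree is less than $\tau$ times its degree in $H$. This removes at most $2\tau|E(H)|$ edges. So at least a $\tau$ fraction of $U$ survives.

Let $p_u$ be the density, relative to uniform, of the $\ell$-step random walk from $u$ in the pruned graph. Put $p_u=0$ if $u$ was deleted. Transition probabilities in the pruned graph are at most $1/\tau$ times those in $H$. So one step turns a density of $L^2$ norm $x$ into one of norm at most $(1+\lambda_1x)/\tau$. Iterating gives $\|p_u\|_2\le3/\tau$.

By conditional independence of the hosts and Jensen's inequality,
$$\mathbb E\langle p_{u_1},p_{u_2}\rangle\ge\|\mathbb E p_{u_1}\|_2^2\ge\tau^2/4.$$
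Hence at least a $\tau^4/72$ fraction of tests have $\langle p_{u_1},p_{u_2}\rangle\ge\tau^2/8$.

For such a test, run independent $\ell$-step walks in $H$ from both hosts, and condition on their endpoints being equal. Their concatenation is a uniform length-$2\ell$ walk between the hosts. It stays in $E'$ with probability at least
$$\tfrac23\tau^{2\ell}\langle p_{u_1},p_{u_2}\rangle\ge n^{-\gamma/2}.$$
So all these tests are promising.

**Choosing walks.** For each test, choose $\lceil n^\gamma\rceil$ independent uniform length-$2\ell$ walks between its hosts. Let $g(E')=\Omega(n)$ count the promising tests. Let $f(E')$ count the promising tests that receive no walk inside $E'$. Then
$$\mathbb E\,4^{f(E')}\le(1+3e^{-n^{\gamma/2}})^{g(E')}\le2.$$

Let $\mathrm{load}(v)$ count the chosen walks through a vertex $v$, and let $P$ be the transition matrix of $H$. A chosen walk is at $v$ at time $t\le\ell$ with probability
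$$P^t(u_1,v)\,P^{2\ell-t}(v,u_2)/P^{2\ell}(u_1,u_2)\le3P^t(u_1,v).$$
Later times are symmetric. Each host serves $n^{\gamma+o(1)}$ tests, and $\sum_{u\in U}P^t(u,v)=O(1)$. So $\mathbb E\,\mathrm{load}(v)\le n^{2\gamma+o(1)}$. By independence, $\mathbb E\,2^{\mathrm{load}(v)}\le\exp(n^{2\gamma+o(1)})$.

There are $2^{O(n^{1-\gamma})}$ sets $E'$. Therefore
$$\Psi=\sum_{E'}4^{f(E')}2^{-g(E')}+\sum_v2^{\mathrm{load}(v)-\lceil n^{3\gamma}\rceil}$$
has expectation less than $1$.

Each term factors over tests, and there are only polynomially many walks of length $2\ell$. So the method of conditional expectations finds walks with $\Psi<1$ in time $2^{O(n^{1-\gamma})}$. For these walks, all loads are $O(n^{3\gamma})$. Moreover, for every $E'$ of density at least $\rho$, at least a $\tau^4/144$ fraction of tests have a walk inside $E'$.

**The system.** A vertex of $H$ stores labels for the left vertices it hosts, and one right label for each chosen walk through it. An edge checks that its endpoints agree on the label of each walk using it. The first and last edges of a walk also check that this label is the required projection of the hosted label.

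These circuits have size $O(n^{3\gamma})$, and completeness is clear. A test passes whenever one of its walks uses only satisfied edges. So satisfying a $\rho$ fraction of the edges passes more than a $\sigma$ fraction of the tests, and $\varphi$ is then satisfiable. ∎

### Shortening the answers

In the next lemma it is essential that $\rho$ and $C$ do not depend on the degree of $H$.

**Lemma 10.** For every $\lambda\in(0,1)$ there are $\rho>0$ and $C$ such that the following holds. For each $M\ge2$ there is a side space $\mathcal Q$ with $|\mathcal Q|\le M^C$ and $\mathrm{mc}(q,q')\le\lambda$. Every $M$-bit system on a graph $H$ of degree at most $\Delta$ can be converted in polynomial time to a game over $H$, with side space $\mathcal Q$ and $O_\lambda(\Delta)$-bit answers, such that:

- if the system is satisfiable, the game has a perfect strategy;
- if the game has value greater than $\lambda$, some assignment satisfies a $\rho$ fraction of the system.

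*Proof.* Fix an explicit binary linear code $\mathrm{Enc}$ on $M$-bit messages, with polynomial length and relative distance at least $1/4$. Apply the assignment tester to a circuit accepting exactly the triples
$$(\mathrm{Enc}(y),\mathrm{Enc}(y'),\mathrm{Enc}(C'))\quad\text{with }C'(y,y')=1.$$
The resulting 3CNF depends only on $M$.

A *view* is a clause together with a position $i$ of the code. It has six *slots*: the three variables of the clause, and the $i$th variable of each of the three codewords. A *legal reply for edge $e$* consists of six bits, of which the first three satisfy the clause and the sixth equals $\mathrm{Enc}(C_e)_i$.

To sample a *matched pair*, choose a uniform view and slot. Then choose a second uniform view and slot, conditioned on holding the same variable. Each view is marginally uniform.

**Decoding claim.** Put $\xi=c_0/48$. Suppose two randomized rules give legal replies for $e$. Suppose that, run independently on a matched pair, they disagree on the matched slots with probability at most $4\xi$. Then there are $y,y'$ with $C_e(y,y')=1$ such that, on a uniform view, each of the following has probability at least $0.98$:

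- the first rule's fourth bit is $\mathrm{Enc}(y)_i$;
- the second rule's fifth bit is $\mathrm{Enc}(y')_i$.

To prove this, let $\Pi$ give each variable the majority value reported by the second rule. Given the variable, the two reported bits are independent. So the second bit differs from $\Pi$ with probability at most $4\xi$, and the first with probability at most $8\xi$. Each rule therefore agrees with $\Pi$ on all six slots, except with probability at most $c_0$.

It follows that $\Pi$ violates at most a $c_0$ fraction of the clauses. Each of its three input blocks is thus within $0.01$ of the corresponding block of an accepted triple. The third block is also within $0.01$ of $\mathrm{Enc}(C_e)$, so the circuit in that triple is $C_e$. The claim follows.

**The game.** Choose $s_0$ with $(1-\xi)^{s_0}<\lambda$. Then choose $L$ large in terms of $\lambda$.

For $s\le s_0$, define a game $\mathcal G_s$ as follows. Each prover receives its vertex and $L$ views. Of these, $s$ come from independent matched pairs, and the rest are independent and uniform. The two lists are independently shuffled, and the slots are not revealed.

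Each prover gives a legal reply for every view and every edge at its vertex. The first prover's fourth bits must not depend on the edge, and neither must the second prover's fifth bits. For the chosen edge, the verifier checks agreement on the $s$ matched slots.

Our game is $\mathcal G_{s_0}$. Completeness and the size bounds are immediate.

For the correlation bound, note that the two lists are independent given the matched pairs. The conditional expectation of a function $f$ of one list equals that of its symmetrization given the first $s_0$ views. Conditional expectations on disjoint groups of $s_0$ views are uncorrelated and have equal variance. That variance is therefore at most $\mathrm{Var}(f)/\lfloor L/s_0\rfloor$. Hence $\mathrm{mc}(q,q')\le1/\lfloor L/s_0\rfloor\le\lambda$.

**Soundness.** Fix a strategy of value greater than $\lambda$. We may assume that it always obeys the required format. Regard the shuffles as the provers' private randomness, so that the strategy is symmetric in the views. Let $\beta_s$ be its value in $\mathcal G_s$. Then $\beta_0=1$.

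Fix $s<s_0$, an edge $e$, the first $s$ matched pairs $\mu$, and $b\in\{0,1\}^s$. Let $W$ and $W'$ be the events that the first and second prover, respectively, report $b$ on the matched slots for $e$. Let $p,p'$ be their probabilities over the remaining views and the private randomness. Then
$$\beta_s=\mathbb E_{e,\mu}\sum_b pp'.$$

Let $g$ be the probability of $W$ given view $s+1$. Symmetry and orthogonality give $(L-s)\mathrm{Var}(g)\le1$. So $\mathbb E|g-p|\le\zeta$, where $\zeta=(L-s_0)^{-1/2}$. The same holds for $W'$.

Define a reply rule by sampling the first prover's reply to view $s+1$, conditioned on that view and on $W$. If this conditioning is impossible, use any legal reply. Define the second rule from $W'$ in the same way. Let $\mathrm{err}(e,\mu,b)$ be their probability of disagreeing on a matched pair. Then
$$\beta_{s+1}\le\mathbb E_{e,\mu}\sum_b pp'(1-\mathrm{err})+2^{s_0+1}\zeta. \tag{6}$$

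For large $L$, (6) implies that every $\beta_s$ is at least $\lambda/2$. By the choice of $s_0$, some $s<s_0$ has $\beta_{s+1}\ge(1-\xi)\beta_s$. For this $s$ and large $L$, (6) gives
$$\mathbb E_{e,\mu}\sum_b pp'\,\mathrm{err}\le2\xi\beta_s.$$

So terms with $\mathrm{err}\le4\xi$ contribute at least $\lambda/4$ to $\beta_s$. Terms with $pp'<p_0:=\lambda2^{-s_0}/8$ contribute at most $\lambda/8$. Since $\sum_b pp'\le1$, we can fix $\mu$ so that at least a $\lambda/8$ fraction of the edges have some $b$ with
$$\mathrm{err}\le4\xi,\qquad p,p'\ge p_0.$$

For such an edge $e=uu'$, the decoding claim gives $y,y'$ with $C_e(y,y')=1$. Conditioned on $W$, the law of view $s+1$ is within $\zeta/p_0\le0.01$ of uniform. By symmetry, conditioned on $W$, the fourth bit for each of the last $L-s$ views disagrees with $\mathrm{Enc}(y)$ with probability at most $0.03$.

Let $A(u,y)$ be the event that at most a $0.06$ fraction of those bits disagree with $\mathrm{Enc}(y)$. Markov's inequality gives $\Pr A(u,y)\ge p_0/2$. This event does not refer to $e$, because the fourth bits do not depend on the edge.

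For $y\ne\tilde y$, the code distance and Hoeffding's inequality give
$$\Pr[A(u,y)\cap A(u,\tilde y)]\le e^{-2(0.13)^2(L-s)}.$$
By inclusion–exclusion, for large $L$ the list $\{y:\Pr A(u,y)\ge p_0/2\}$ has fewer than $K=\lceil4/p_0\rceil$ members.

Define lists on the other side in the same way. Choosing a random member of each nonempty list satisfies at least a $\rho=\lambda/(8K^2)$ fraction of the edges in expectation. ∎

### Completing the proof

Choose the constants in this order:

1. $r,\lambda$ from Proposition 6, applied with $\varepsilon/3$;
2. $\rho,C$ from Lemma 10;
3. $\gamma\in(0,1/2)$ with $4\gamma Cr^2\le\beta$;
4. $\lambda_1\le\lambda$ from Lemma 9.

Take $X$ from Lemma 7 with $N_0=\lceil n^{1-\gamma}\rceil$. Apply Lemmas 9 and 10 to each $H_{B,B'}$, and combine the games by Lemma 8. The result has a constant-size alphabet, and
$$|\Omega|=O\big(n^{1-\gamma}\,n^{4\gamma Cr^2}\big)=O(n^{1+\beta}).$$
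It has a perfect strategy if $\varphi$ is satisfiable, and is $\lambda$-good otherwise. Balance it and apply Proposition 6. Every step except Lemma 9 takes polynomial time. ∎

## 8. Proof of Theorem 3

We combine the permutations in (4) with a truncated kernel of the kind used in [CMM].

Fix a rational optimal basic LP solution for the given gap instance, with denominator $R$. The construction of [GT] replaces each variable by $n$ copies and samples $\Theta(n)$ random copies of constraints. By [GT, Sections 3 and 5], after deleting $o(n)$ constraints one obtains an instance on $N=\Theta(n)$ variables such that:

- its optimum is less than $s+\varepsilon$;
- its variable–constraint incidence graph has girth at least some $g=\Theta(\log N)$;
- the copied LP solution has value at least $c-\varepsilon/2$.

Represent this LP solution by maps $f_v:[R]\to[q]$, $f_e:[R]\to[q]^e$ and permutations $\pi_{e,v}$ as in (4). Form the $R$-fold cover of the incidence graph that joins $(e,i)$ to $(v,\pi_{e,v}(i))$. It has girth at least $g$, and distinct nodes in the same fibre are at distance at least $g$.

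Let $d$ be distance in the cover. Put $\ell=\lfloor g/3\rfloor$, fix $p\in(0,1)$, and define
$$K(y,y')=p^{d(y,y')}\,\mathbf 1[d(y,y')\le\ell]+(1-p)\,\mathbf 1[y=y'].$$

**Claim.** $K$ is positive semidefinite on every set $S$ of at most $t$ nodes, provided $t^3(\ell+1)p^\ell\le1-p$.

Take the union of all paths of length at most $\ell$ between nodes of $S$, including paths of length zero. By the girth bound, it has at most $t^2(\ell+1)$ nodes. Keep each of its edges independently with probability $p$. The matrix of connection probabilities on $S$ is positive semidefinite, because it is an average of indicator matrices of partitions.

Its $(y,y')$ entry differs from $p^{d(y,y')}\mathbf 1[d(y,y')\le\ell]$ by at most the probability that some length-$\ell$ path from $y$ is kept. Such paths have distinct endpoints, so this probability is at most $t^2(\ell+1)p^\ell$. The error matrix therefore has operator norm at most $1-p$, and the diagonal term of $K$ absorbs it. This proves the claim.

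For fixed $p$, the claim allows $t=N^{\Omega(1)}$. Given a set $S$ of at most $t/R$ variables and constraints, sample a centred Gaussian vector $Z$ on $S\times[R]$ with covariance $K$. For $u\in S$, let $i_u$ maximize $Z_{(u,i)}$. Give each variable $v\in S$ the value $f_v(i_v)$.

Gaussian marginals are determined by the corresponding submatrices of $K$. So these local distributions are exactly consistent, and they form a Sherali–Adams solution of level $N^{\Omega(1)}$.

For $v\in e$, the $R$ pairs $(Z_{(e,i)},Z_{(v,\pi_{e,v}(i))})$ are i.i.d. with correlation $p/(2-p)$. Choose $p$ close enough to $1$, in terms of $R,k,\varepsilon$, that $i_v=\pi_{e,v}(i_e)$ except with probability $\varepsilon/(2k)$.

By (4), the variables of $e$ then receive the tuple $f_e(i_e)$ with probability at least $1-\varepsilon/2$. Since $i_e$ is uniform, $f_e(i_e)$ has the distribution prescribed by the basic LP solution. The Sherali–Adams value is therefore at least $c-\varepsilon$. ∎
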